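\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Discontinuous radial Fourier multipliers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $d\geq 2$ and every $p$ with $|\frac1p-\frac12|<\frac1{2d}$, there is a radial Fourier multiplier that is bounded on $L_p(\R^d)$ and has a discontinuous symbol. Near the unit sphere the symbol can be $\sin(\log\log(1/|1-|\xi|^2|))$. This answers two questions of de la Salle, and the range of $p$ is optimal except possibly for its endpoints.

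The proof combines a weighted inequality with no logarithmic loss, obtained from quaternionic plurisubharmonic functions, with a Carleson embedding theorem for approximate solutions of the Helmholtz equation. The weighted inequality also shows that the $L_2$-normalized eigenfunctions of flat tori are uniformly bounded in $L_{2d/(d-1)}$.
\end{abstract}
\maketitle

\section{Introduction}

By Fefferman's theorem \cite{Fef}, the multiplier of the ball in $\R^d$, $d\geq2$, is unbounded on $L_p$ for all $p\neq2$. In contrast, the Bochner--Riesz multipliers $(1-|\xi|^2)_+^\varepsilon$ are bounded for all $\varepsilon>0$ when $|\frac1p-\frac12|\leq\frac1{2d}$. This is due to Carleson and Sj\"olin \cite{CSj} in the plane. In general it follows from the local smoothing conjecture, recently proved in all dimensions by OpenAI \cite{OAI}; see also \cite{Wang}. In this range of $p$, a radial symbol therefore cannot jump, but it need not be H\"older continuous with any given exponent. Must it be continuous?

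De la Salle \cite{dlS} was led to this problem by operator algebras. He showed that a very weak modulus of continuity for radial Schur multipliers on the $d$-sphere would rule out the operator space approximation property for the non-commutative $L_p$ space of $\mathrm{SL}_{2d-1}(\Z)$. He then isolated two Euclidean problems \cite[Questions 1.6 and 1.8]{dlS}.

\begin{que}\label{q1}
For $p\neq 2$, can a radial Fourier multiplier be bounded on $L_p(\R^d)$ although its symbol is discontinuous away from the origin?
\end{que}
\begin{que}\label{q2}
Can its symbol be $\sin(\log\log(1/|1-|\xi|^2|))$ near the unit sphere?
\end{que}

He also proved that a positive answer in dimension $d$ implies a form of the Kakeya conjecture in $\R^d$. Our main result answers both questions positively in every dimension.

\begin{thm}\label{thm:main}
Let $d\geq2$ and $|\frac1p-\frac12|<\frac1{2d}$. Let $\psi:\R\to\C$ be a bounded smooth function that vanishes on $(-\infty,1]$ and satisfies $\sup_u|u\psi^{(j)}(u)|<\infty$ for every $j\geq1$. Then the Fourier multiplier with symbol
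\[ m(\xi)=\psi\Big(\log\frac1{|1-|\xi|^2|}\Big)\]
is bounded on $L_p(\R^d)$.
\end{thm}

For Question~\ref{q2}, take $\psi(u)=\sin\log u$ for large $u$. When $|\frac1p-\frac12|>\frac1{2d}$, all radial $L_p$-multipliers have continuous symbols away from the origin \cite[\S1.2]{dlS}. So $\frac1{2d}$ is the exact threshold for Question~\ref{q1}.

The known estimates near a sphere lose a power of a logarithm. This is so in the plane \cite{Cor,See,CSe}, and also for the square function estimates recently obtained in all dimensions \cite{Tem}. Some loss is unavoidable for a symbol that varies at a single scale, because of Besicovitch sets. Moreover, even bounds without loss would not be enough, since a discontinuous symbol has infinitely many pieces of size one. The proof has one part for each of these difficulties.

\subsection{One scale, without loss}
We cut $m$ into pieces on which $\log(1/|1-|\xi|^2|)$ varies by a bounded factor. Each piece is an average of the Schr\"odinger group for a measure dominated by $dt/(|t|\log R)$, over times up to $R$. Theorem~\ref{thm:weight} is a weighted inequality for such averages, at the critical exponent and with a constant independent of $R$.

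To prove it, we majorize the weight by a quaternionic plurisuperharmonic function with truncated logarithmic poles along $\R^d$. Integrated against a wave packet transform, this function becomes superharmonic in a three-dimensional time variable. The poles gain exactly the power of $\log R$ that is lost elsewhere.

This part has a consequence of independent interest.

\begin{thm}\label{thm:tori}
Let $d\geq2$. There is $C_d$ such that every eigenfunction $u$ of the Laplacian on a flat $d$-dimensional torus satisfies $\|u\|_{2d/(d-1)}\leq C_d\|u\|_2$, for the normalized measure.
\end{thm}

For $d=2$ this is the inequality of Cooke and Zygmund \cite{Zyg}. For $d\geq3$, decoupling \cite{BD} gives a larger exponent, but loses an arbitrarily small power of the eigenvalue. We are not aware of an earlier bound without loss for any exponent above $2$.

\subsection{Summing the scales}
The pieces of $m$ behave somewhat like martingale differences. However, the analogues of the conditional expectations are not positive operators, and their ranges consist of oscillating functions. The Carleson embedding theorem fails for general operator-valued data \cite{NTV}, so there is no abstract way to sum the pieces. We first show that an approximate solution of the Helmholtz equation cannot concentrate on a set that is sparse at a much smaller scale (Proposition~\ref{prop:sparse}). A chaining argument then gives the embedding that we need (Theorem~\ref{thm:carleson}).

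\subsection{Sources and limitations}
The quaternionic Monge--Amp\`ere operator is due to Alesker \cite{Ale}. Our envelope construction follows Bedford and Taylor \cite{BT}, and our integration by parts is B{\l}ocki's \cite{Blo}. The poles play the role of the prescribed zeros in the polynomial method of Dvir \cite{Dvi} and Arsovski \cite{Ars}. The chaining is of the Menshov and Christ--Kiselev type \cite{CK}, and random grids are used as in \cite{NTV2}.

A conserved current and auxiliary energies appear in the recent work on local smoothing \cite{OAI,Tem}. We have not been able to compare that construction with ours in detail. We claim no priority for the current of Lemma~\ref{lem:current}, nor for the use of quaternionic potential theory in this subject. No result of those papers is used here.

We do not treat the endpoints $|\frac1p-\frac12|=\frac1{2d}$. Our proof is commutative, and it does not decide the questions of \cite{dlS} on Schur multipliers and on the approximation property.

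\subsection*{Organization}
Section~\ref{sec:prelim} fixes the scales and recalls the quaternionic calculus. Section~\ref{sec:weight} proves the weighted inequality. Sections~\ref{sec:sparse} and~\ref{sec:carleson} derive the non-concentration estimate and the Carleson embedding. Section~\ref{sec:final} proves Theorems~\ref{thm:main} and~\ref{thm:tori}.

\section{Preliminaries}\label{sec:prelim}

We fix $d\geq2$ and set $p_d=\frac{2d}{d-1}$, so that $p_d/2$ is conjugate to $d$. Implicit constants depend only on $d$, $\psi$ and fixed cutoff functions, unless indicated otherwise. We write $f(x)=\int\hat f(\xi)e^{i\xi\cdot x}d\xi$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\omega_L(x)=L^{-d}\langle x/L\rangle^{-10d}$.

\subsection{Scales}
Let $L_0\geq100d$ be a power of $2$, and let $L_k=L_0^{10^k}$. A \emph{grid} is a common translate of the nested partitions $\cD_k$ of $\R^d$ into the cubes $L_k(z+[0,1)^d)$, $z\in\Z^d$. We write $\E_k$ for the conditional expectation on $\cD_k$. The \emph{density} of a set $E$ in a cube $Q$ is $|E\cap Q|/|Q|$.

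Let $h(\xi)=(|\xi|^2-1)/2$, and let $H=-(\Delta+1)/2$ be the multiplier with symbol $h$. Denote by $\cS_k$ the space of $L_2$ functions with spectrum in $\{|h|\leq L_k^{-1}\}$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $P_k$ be the multiplier with symbol $\chi(\log(1/|h|)/\log L_k)$. It maps $L_2$ into $\cS_k$, and it is the identity on $\cS_{k+1}$. Set
\[ T_k=m(D)(P_k-P_{k+1}).\]
The symbols of $T_k$ and of $P_k-P_{k+1}$ are supported in the shell
\[\Sigma_k=\{L_{k+1}^{-2}\leq|h|\leq L_k^{-1}\}.\]
These shells have bounded overlap. The operator $m(D)-\sum_{k\geq2}T_k$ has a smooth compactly supported symbol.

Both $P_k$ and $T_k$ are of the form $a(H)$, with $a$ even, uniformly bounded, supported in $[-L_k^{-1},L_k^{-1}]$ and constant on $[-L_{k+1}^{-2},L_{k+1}^{-2}]$. Moreover $|a^{(j)}(h)|\lesssim_j|h|^{-j}/\log L_k$ for $j\geq1$.

\begin{lem}\label{lem:kernel}
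Let $T$ be $P_k$ or $T_k$. Set $\rho=L_k^{1/2}$, $R=L_{k+2}$ and $N=\log R$. Then $T=\int\check a(t)e^{-itH}dt$ with
\[|\check a(t)|\lesssim\kappa(t):=N^{-1}(\rho+|t|)^{-1}\langle t/R\rangle^{-2}.\]
For every $M$, the convolution kernel of $T$ is $O_M(|x|^{-M})$ on $|x|\geq L_{k+2}$. For $P_k$ this holds on $|x|\geq L_{k+1}$.
\end{lem}
\begin{proof}
Clearly $|\check a|\lesssim L_k^{-1}$. As $a$ is even, $\check a(t)=-\frac1{\pi t}\int_0^\infty a'(h)\sin(th)dh$. Cut this integral at $1/|t|$ and integrate by parts in the outer piece. This gives $|\check a(t)|\lesssim1/(N|t|)$. Finally $|\check a(t)|\lesssim|t|^{-3}\|a'''\|_1\lesssim N^{-1}R^2|t|^{-3}$.

The derivatives of order $j$ of the symbol are $O(L_{k+1}^{2j})$, and $O(L_k^{2j})$ for $P_k$. The kernel bounds follow by integration by parts.
\end{proof}

\subsection{Quaternionic plurisubharmonic functions}
Write the points of $\HH^d$ as $q=a+y\jj$ with $a,y\in\C^d$. We only consider real functions of $(x,y)\in\R^d\times\C^d$, where $x=\re a$. A continuous function $\phi$ is \emph{plurisubharmonic} (psh) if $z\mapsto\phi(q+uz)$ is subharmonic on $\HH$ for all $q,u\in\HH^d$. Equivalently, the hyperhermitian form
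\[\cH\phi(u)=\tfrac14\Delta_z\phi(q+uz)|_{z=0}\]
is nonnegative in the sense of distributions.

Let $X_j=\frac12\partial_{x_j}$ and $Y_j=\partial_{y_j}$. If $u=\alpha+\bar\beta\jj$ and $z=\sigma+\sigma'\jj$, then $\partial_\sigma=\alpha\cdot X+\beta\cdot\bar Y$ and $\partial_{\sigma'}=\alpha\cdot Y-\beta\cdot X$. Dot products are complex bilinear. Therefore
\begin{equation}\label{eq:hess}
\cH\phi(u)=\re\sum_{i,j}\Big[(A_{ij}X_i+B_{ij}\bar Y_i)X_j\phi+(A_{ij}Y_i-B_{ij}X_i)\bar Y_j\phi\Big],
\end{equation}
where $A_{ij}=\alpha_i\bar\alpha_j+\bar\beta_i\beta_j$ and $B_{ij}=\beta_i\bar\alpha_j-\beta_j\bar\alpha_i$.

Let $\det$ be the Moore determinant, and let $D(\phi_1,\dots,\phi_d)$ be the mixed discriminant of $\cH\phi_1,\dots,\cH\phi_d$. We use the following facts \cite[\S\S1.1 and 2.1]{Ale}, \cite{WW}.
\begin{itemize}
\item The Moore determinant extends the determinant of complex hermitian matrices. The mixed discriminant is symmetric, multilinear, and nonnegative on nonnegative forms. In particular it is monotone on such forms.
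\item For smooth functions, one of which has compact support, the integral $\int\phi_0D(\phi_1,\dots,\phi_d)$ is symmetric in $\phi_0,\dots,\phi_d$.
\end{itemize}
The second fact passes from $\HH^d$ to $\R^d\times\C^d$ by inserting a slowly varying cutoff in $\operatorname{Im}a$.

We also need that $-(1+|x|^2+|y|^2)^{-1/2}$ is psh. Indeed, $r=|x|^2+|y|^2$ satisfies $\Delta_zr=6|u|^2$ and $|\nabla_zr|^2\leq4r|u|^2$, and $g(r)=-(1+r)^{-1/2}$ is concave with $\frac32g'+rg''\geq0$.

\section{A weighted inequality at one scale}\label{sec:weight}

The goal of this section is the following inequality.

\begin{thm}\label{thm:weight}
Let $k\geq1$, let $T$ be $P_k$ or $T_k$, and fix a grid. For every nonnegative $w\in L_d+L_\infty$ there is $\Phi\geq0$, constant on the cubes of $\cD_{k-1}$, such that
\begin{equation}\label{eq:weight}
\int w|Tf|^2\leq\int\Phi|f|^2\qquad(f\in L_2).
\end{equation}
It satisfies $\|\Phi\|_d\lesssim\|w\|_d$. For every cube $Q$ of side $\lambda\geq L_{k+2}$, it also satisfies
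\begin{equation}\label{eq:local}
\int_Q\Phi^d\lesssim\int w(x)^d\,(1+\dist(x,Q)/\lambda)^{-2d}dx.
\end{equation}
\end{thm}

By duality and H\"older's inequality, it implies
\begin{equation}\label{eq:Lp}
\|P_kf\|_{p_d}\lesssim\big\|(\E_{k-1}|f|^2)^{1/2}\big\|_{p_d}.
\end{equation}

\subsection{An envelope with logarithmic poles}

\begin{lem}\label{lem:envelope}
Let $R\geq10$. Let $w=w_0*\omega_1$, where $w_0\in L_d$ is nonnegative with compact support. There is a continuous $G$ on $\R^d\times\C^d$ such that $-G$ is psh, $0\leq G\lesssim\|w\|_\infty$, $G(x,y)\geq w(x)$ for $|y|\leq1/R$, and
\begin{equation}\label{eq:trace}
\iint G(x,y)^d\langle x/R\rangle^{-2d}\langle y\rangle^{-4d}dx\,dy\lesssim\int w^d.
\end{equation}
\end{lem}
\begin{proof}
Set $N=\log R$ and $\ell(y)=\log(|y|^2+R^{-2})$. Fix a smooth $\chi_0:\C^d\to[0,1]$, supported in $|y|\leq\frac12$ and equal to $1$ on $|y|\leq\frac14$. Define
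\[\theta(x,y)=N^{-1}w(x)\chi_0(y)\ell(y).\]
Then $-Cw\leq\theta\leq0$, and $\theta\leq-w$ for $|y|\leq1/R$. Let $\phi$ be the supremum of the psh functions below $\theta$, and let $G=-\phi$. Comparing with constants gives $G\lesssim\|w\|_\infty$. Comparing with a large multiple of $-(1+|x|^2+|y|^2)^{-1/2}$ shows that $G$ tends to $0$ at infinity.

\emph{Regularity.} The first and second derivatives of $\theta$ are bounded. So there is $C'$, depending on $\theta$, with the following property. If $\phi_1,\phi_2\leq\theta$ are psh, then the psh functions
\[\phi_1(\cdot+v)-C'|v|\quad\text{and}\quad\tfrac12\big(\phi_1(\cdot+v)+\phi_2(\cdot-v)\big)-C'|v|^2\]
are below $\theta$. Hence $\phi$ is Lipschitz, psh and semiconcave. The distribution $\cH\phi$ is nonnegative and bounded above, so it is a bounded function. By Alexandrov's theorem, it is given almost everywhere by a second order Taylor expansion of $\phi$.

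\emph{The mass.} Let $q_0$ be a point where $\phi$ has such an expansion. If $\phi(q_0)<\theta(q_0)$, then $\det\cH\phi(q_0)=0$. Otherwise, subtract $\varepsilon|q-q_0|^2$ from the Taylor polynomial and add a small constant. This gives a psh function that is below $\theta$ on a small ball, below $\phi$ on its boundary, and above $\phi$ at $q_0$. Its maximum with $\phi$ on that ball contradicts the definition of $\phi$.

If $\phi(q_0)=\theta(q_0)$, then $0\leq\cH\phi\leq\cH\theta$ at $q_0$. Put $r=|y|+1/R$. Since $|\nabla w|+|\nabla^2w|\lesssim w$,
\[\cH\theta\leq N^{-1}w\,(\cH\ell+Cr^{-1}\mathrm{Id})\,1_{|y|\leq1/2}.\]
The form $\cH\ell$ is the complex Hessian of $\ell$. It has $d-1$ eigenvalues comparable to $r^{-2}$ and one comparable to $R^{-2}r^{-4}$. Therefore
\begin{equation}\label{eq:mass}
\int\det\cH\phi\lesssim N^{-d}\int w^d\int_{|y|\leq1}r^{2-2d}(R^{-2}r^{-4}+r^{-1})\,dy\lesssim N^{-d}\int w^d.
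\end{equation}

\emph{Integration by parts.} Let $-g$ be the Newtonian potential on $\R\times\C$ of the function $\langle x/R\rangle^{-2}\langle y\rangle^{-4}$. Then $-CN\leq g\leq0$. The functions $g_j=g(x_j,y_j)$ are psh, with $\cH g_j(u)=\frac14(\Delta g)|u_j|^2$. Thus
\[D(g_1,\dots,g_d)\gtrsim\langle x/R\rangle^{-2d}\langle y\rangle^{-4d}.\]
Let $\tilde\phi$ be a mollification of $\phi$. Let $\vartheta$ be smooth and convex, vanishing on a neighbourhood of $(-\infty,0]$, with $0\leq\vartheta'\leq1$. Then $v=\vartheta(-\tilde\phi)$ is supported in a compact set $K$, which can be taken independent of the mollification. Also $\cH(v^j)\geq-jv^{j-1}1_K\cH\tilde\phi$ for $j\geq1$. As $g_j\leq0$, we get
\begin{align*}
\int v^jD(g_1,\dots,g_j,\tilde\phi,\dots,\tilde\phi)&=\int g_jD(g_1,\dots,g_{j-1},v^j,\tilde\phi,\dots,\tilde\phi)\\
&\lesssim N\int_Kv^{j-1}D(g_1,\dots,g_{j-1},\tilde\phi,\dots,\tilde\phi).
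\end{align*}
Hence $\int v^dD(g_1,\dots,g_d)\lesssim N^d\int_K\det\cH\tilde\phi$. Remove the mollification by dominated convergence, and let $\vartheta(t)$ tend to $t_+$. The factor $N^d$ cancels with \eqref{eq:mass}, which gives \eqref{eq:trace}.
\end{proof}

\subsection{Superharmonicity in time}
Let $\zeta=(t,\tau)\in\R\times\C=\R^3$, with $s=|\tau|\neq0$. For $\hat f\in C_c^\infty$, define
\[E_\xi=s^{-d/2}e^{i(\xi\cdot x-t|\xi|^2/2)}e^{-|y-\tau\xi|^2/(2s)},\qquad\Psi_f(\zeta;x,y)=\int\hat f(\xi)E_\xi\,d\xi.\]
By Plancherel's theorem, $\iint|\Psi_f|^2dx\,dy=\pi^d\|f\|_2^2$.

\begin{lem}\label{lem:current}
If $\phi$ is bounded and psh on $\R^d\times\C^d$, then $\zeta\mapsto\iint\phi|\Psi_f|^2dx\,dy$ is subharmonic on $\{\tau\neq0\}$.
\end{lem}
\begin{proof}
By mollification we may assume that $\phi$ is smooth with bounded derivatives. We regard $(t,\tau)$ as an additional pair of coordinates $(x_0,y_0)$, and use \eqref{eq:hess} in $\HH^{d+1}$. Put
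\[V=y/\tau,\qquad c_\xi=\big(1,\tfrac12(\xi+V)\big)\in\C^{d+1},\qquad\nu=i\bar\tau/s.\]
Let $\alpha=\int\hat f(\xi)c_\xi E_\xi d\xi$ and $\beta=\nu\int\hat f(\xi)\bar c_\xi E_\xi d\xi$. Let $\mathcal L$ be the operator \eqref{eq:hess} with these variable coefficients. We claim that, for every $j$,
\begin{equation}\label{eq:closed}
\sum_i(X_iA_{ij}+\bar Y_iB_{ij})=0,\qquad\sum_i(Y_iA_{ij}-X_iB_{ij})=0.
\end{equation}

Write $c=c_\xi$, $c'=c_{\xi'}$ and $e=E_\xi\overline{E_{\xi'}}$. Then $A_{ij}$ and $B_{ij}$ are the integrals against $\hat f(\xi)\overline{\hat f(\xi')}$ of
\[(c_i\bar c'_j+c'_i\bar c_j)e\quad\text{and}\quad\nu(\bar c_i\bar c'_j-\bar c'_i\bar c_j)e.\]
It suffices to check \eqref{eq:closed} for these two expressions. Set
\[\gamma=\tfrac14(\xi-\xi')\cdot(V-\xi'),\qquad\gamma'=\tfrac14(\xi-\xi')\cdot(V-\xi).\]
Differentiating the phase of $e$ gives
\[c\cdot Xe=i\gamma e,\quad c'\cdot Xe=i\gamma'e,\quad\bar c\cdot Xe=i\bar\gamma e,\quad\bar c'\cdot Xe=i\bar\gamma'e.\]
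The modulus of $e$ is $s^{-d}\exp(-\frac s2|V-\xi|^2-\frac s2|V-\xi'|^2)$. We have
\[(c\cdot Y)s=\frac s{2\tau},\quad(c\cdot Y)V=\frac{\xi-V}{2\tau},\quad(c\cdot Y)\bar V=0,\quad\sum_iY_ic_i=\frac d{2\tau}.\]
It follows that
\begin{align*}
\sum_iY_i(c_ie)&=-\frac s\tau\bar\gamma e,&\sum_iY_i(c'_ie)&=\frac s\tau\bar\gamma'e,\\
\sum_i\bar Y_i(\bar c_ie)&=-\frac s{\bar\tau}\gamma e,&\sum_i\bar Y_i(\bar c'_ie)&=\frac s{\bar\tau}\gamma'e.
\end{align*}
Moreover $(\bar c\cdot\bar Y)(\nu\bar c')=\frac\nu{2\bar\tau}(1,\frac{\xi+\xi'}2)=(\bar c'\cdot\bar Y)(\nu\bar c)$.

Since $\nu s/\bar\tau=i$, the two sums in the first identity of \eqref{eq:closed} are $\pm i(\gamma\bar c'_j+\gamma'\bar c_j)e$. Since $i\nu=-s/\tau$, both sums in the second identity equal $\frac s\tau(\bar\gamma'\bar c_j-\bar\gamma\bar c'_j)e$. This proves the claim.

The matrix $A$ is hermitian and $B$ is antisymmetric, so \eqref{eq:closed} shows that $\mathcal L$ is formally self-adjoint. Let $g\geq0$ be a test function of $\zeta$, supported in $\{\tau\neq0\}$. As $A_{00}=2|\Psi_f|^2$, we have $\mathcal Lg=\frac12|\Psi_f|^2\Delta g$. The coefficients of $\mathcal L$ are Schwartz functions of $(x,y)$, locally uniformly in $\zeta$. We can therefore integrate by parts:
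\[\tfrac12\int\phi|\Psi_f|^2\Delta g=\int g\,\mathcal L\phi\geq0.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weight}}
Let $L=L_{k-1}$. In the notation of Lemma~\ref{lem:kernel}, $\rho=L^5$ and $R=L^{1000}$. We first treat a weight $w_0$ supported in one cube $Q\in\cD_{k+2}$, and functions $f$ supported in $3Q$. We may assume that $Q$ is centered at $0$. Let $w=w_0*\omega_1$, and let $G$ be given by Lemma~\ref{lem:envelope}. Note that $\|w\|_\infty+\|w\|_d\lesssim\|w_0\|_d$. Put $\mathcal E=R^{-2}\|w_0\|_d\|f\|_2^2$.

Take a smooth partition of unity $\sum_{\theta\in L^{-1}\Z^d}\varphi(L(\xi-\theta))=1$, with $\varphi$ supported in $[-1,1]^d$. Let $f_\theta$ be the corresponding pieces of $f$, and let $f'=\sum_{|\theta|\leq2}f_\theta$. Then $Tf=Tf'$. This function has spectrum in a fixed ball, so $|Tf|^2\lesssim|Tf|^2*\omega_1$. Since $\int\kappa\lesssim1$, the Cauchy--Schwarz inequality gives
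\begin{equation}\label{eq:step1}
\int w_0|Tf|^2\lesssim\int\kappa(t)\int w|e^{-itH}f'|^2dx\,dt.
\end{equation}

For $\hat g\in C_c^\infty$, let $F_g(\zeta)=\iint G|\Psi_g|^2$. This function is nonnegative, bounded, and superharmonic outside a line of $\R^3$. A line is polar, so the Riesz decomposition applies:
\[F_g=\text{const}+\int|\cdot-\zeta'|^{-1}d\mu(\zeta'),\]
with a nonnegative constant and $\mu\geq0$. Denote by $\mathcal M_r$ the average over the region $\{|t|\leq r\leq|\tau|\leq2r\}$. Then $\mathcal M_r(|\cdot-\zeta'|^{-1})$ is comparable to $(r+|\zeta'|)^{-1}$, so
\begin{equation}\label{eq:step2}
\mathcal M_\rho F_g\lesssim\mathcal M_1F_g.
\end{equation}

\emph{Near the axis.} Let $\frac14R^{-2}\leq s\leq\frac12R^{-2}$ and $|y|\leq\sqrt s$. For $|\xi|\leq3$ we have
\[e^{-|y-\tau\xi|^2/(2s)}=e^{-|y|^2/(2s)}(1+O(1/R)),\]
and $G(x,y)\geq w(x)$. By Plancherel's theorem,
\[\int w|e^{-itH}f'|^2\lesssim F_{f'}(t,\tau)+\mathcal E.\]
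Average over these $\tau$. The average of $|(t,\tau)-\zeta'|^{-1}$, for $\zeta'=(t',\tau')$, is $O((|t-t'|+|\tau'|+R^{-2})^{-1})$. With $S=\rho+|\zeta'|$, we claim that
\[\int\frac{\kappa(t)\,dt}{|t-t'|+|\tau'|+R^{-2}}\lesssim\frac1S.\]
This is clear on the set where $|t-t'|+|\tau'|\geq S/4$. On its complement, $\kappa(t)\lesssim(NS)^{-1}\min(1,R^2/S^2)$, and the integral of the other factor is $O(\log(SR^2))$. The claim follows. Together with \eqref{eq:step1} and the Riesz decomposition, it gives
\begin{equation}\label{eq:step3}
\int w_0|Tf|^2\lesssim\mathcal M_\rho F_{f'}+\mathcal E.
\end{equation}

\emph{Far from the axis.} Let $\rho\leq s\leq2\rho$. The integral of $|\Psi_{f_\theta}|^2$ over the set $\{|y/\tau-\theta|\geq2\sqrt d/L\}$ is $O(e^{-L^3/2}\|f\|_2^2)$. The complements of these sets have bounded overlap. Hence $F_{f'}\lesssim\sum_{|\theta|\leq2}F_{f_\theta}+\mathcal E$ for such $s$.

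We now apply \eqref{eq:step2} to each $f_\theta$. For $|t|\leq1\leq s\leq2$, an elementary kernel estimate gives
\[|\Psi_{f_\theta}(\zeta;x,y)|^2\lesssim\langle y\rangle^{-10d}(|f_\theta|^2*\omega_1)(x).\]
Also $\sum_\theta|f_\theta|^2\lesssim|f|^2*\omega_L$, by Bessel's inequality on cubes of side $2\pi L$. With $\bar G(x)=\int G(x,y)\langle y\rangle^{-10d}dy$, inequality \eqref{eq:step3} becomes
\[\int w_0|Tf|^2\lesssim\int\big(\bar G*\omega_L+R^{-2}\|w_0\|_d\big)|f|^2.\]
The weight on the right varies by a bounded factor on cubes of side $L$. By \eqref{eq:trace}, its norm in $L_d(3Q)$ is $O(\|w_0\|_d)$.

\emph{Removing the localization.} By Lemma~\ref{lem:kernel},
\[\int w_0|T(f1_{(3Q)^c})|^2\lesssim\|w_0\|_1\int_{(3Q)^c}\dist(z,Q)^{-10d}|f(z)|^2dz.\]
So \eqref{eq:weight} holds for $w_0$ and all $f$, with a weight $\Phi_Q$ that is constant on the cubes of $\cD_{k-1}$ and satisfies
\[\|\Phi_Q\|_{L_d(Q')}\lesssim(1+\dist(Q,Q')/R)^{-3d}\|w_0\|_d\qquad(Q'\in\cD_{k+2}).\]
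For a general weight, apply this to its restriction to each $Q$, and set $\Phi=\sum_Q\Phi_Q$. Both bounds on $\Phi$ follow by summation.\qed

\section{Non-concentration on sparse sets}\label{sec:sparse}

For $n\geq2$ and $\eta>0$, set
\[\Gamma_n(\eta)=\eta^{\frac1{2d}}+2^{-n/4}\eta^{\frac1{4d}}.\]
Note that $\Gamma_n(\delta\eta)\leq\delta^{\frac1{4d}}\Gamma_n(\eta)$ for $\delta\leq1$.

\begin{prop}\label{prop:sparse}
Let $k\geq0$ and $n\geq2$. Assume that $E$ has density at most $\eta$ in every cube of $\cD_k$. Then
\begin{equation}\label{eq:sparse}
\|1_Eu\|_2\lesssim\Gamma_n(\eta)\|u\|_2\qquad(u\in\cS_{k+n}).
\end{equation}
Moreover, every $u$ in the Sobolev space $W^{2,2}$ satisfies
\begin{equation}\label{eq:sparse2}
\|1_Eu\|_2\lesssim\Gamma_n(\eta)\big(\|u\|_2+L_{k+n+1}\|Hu\|_2\big).
\end{equation}
\end{prop}
\begin{proof}
Let $Z_q$ be the space with norm $\|(\E_k|f|^2)^{1/2}\|_q$. It is an $\ell_q$-sum of Hilbert spaces. By \eqref{eq:Lp} and H\"older's inequality on each cube, $1_EP_{k+1}$ has norm $O(\eta^{1/(2d)})$ on $Z_{p_d}$. Also $P_{k+1}$ is bounded on $Z_{p_d}$, hence on $Z_{p_d'}$ because it is self-adjoint. Interpolating, $1_EP_{k+1}$ has norm $O(\eta^{1/(4d)})$ on $Z_2=L_2$. So
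\begin{equation}\label{eq:half}
\|1_Eu\|_2\lesssim\eta^{\frac1{4d}}\|u\|_2\qquad(u\in\cS_{k+2}).
\end{equation}

We now improve the exponent. Let $\gamma_j$ be the norm of $u\mapsto1_Eu$ on $\cS_j$. For $j\geq k+2$ and $u\in\cS_{j+4}$, let
\[U=\{\E_{j-1}|u|^2>C_0\,\E_{j+2}|u|^2\}.\]
This set has density at most $1/C_0$ in the cubes of $\cD_{j+2}$. By \eqref{eq:half} applied to $U$, we can fix $C_0$ so that $\|1_Uu\|_2\leq\frac12\|u\|_2$.

Write $u=P_j(1_{U^c}u)+P_j(1_Uu)$. The second term belongs to $\cS_j$ and has norm at most $\frac12\|u\|_2$. For the first term, let $\Phi$ be the weight of Theorem~\ref{thm:weight} for $P_j$ and $w=1_E$. By \eqref{eq:local}, $\E_{j+2}\Phi\lesssim\eta^{1/d}$. Therefore
\[\int_E|P_j(1_{U^c}u)|^2\leq\int_{U^c}\Phi\,\E_{j-1}|u|^2\leq C_0\int\Phi\,\E_{j+2}|u|^2\lesssim\eta^{1/d}\|u\|_2^2.\]
So $\gamma_{j+4}\leq C\eta^{1/(2d)}+\frac12\gamma_j$. Together with \eqref{eq:half}, this gives \eqref{eq:sparse}.

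For \eqref{eq:sparse2}, apply \eqref{eq:sparse} to $P_{k+n}u$. The remainder $v=u-P_{k+n}u$ satisfies $\|v\|_{W^{1,2}}\lesssim L_{k+n}^2\|Hu\|_2$. The H\"older and Sobolev inequalities give
\[\|1_Ev\|_2^2\leq\sum_{Q\in\cD_k}|E\cap Q|^{1/d}\|v\|_{L_{p_d}(Q)}^2\lesssim\eta^{1/d}L_k\|v\|_{W^{1,2}}^2,\]
which is enough.
\end{proof}

\section{A Carleson embedding}\label{sec:carleson}

\begin{thm}\label{thm:carleson}
Let $n\geq2$ and $\eta>0$. Let $(E_k)_{k\geq0}$ be disjoint measurable sets such that, for every $l$, the set $\bigcup_{k\leq l}E_k$ has density at most $\eta$ in every cube of side $L_l$. If $g_l\in L_2$ has spectrum in $\Sigma_l$ for each $l$, then
\[\sum_k\int_{E_k}\Big|\sum_{l\geq k+n+3}g_l\Big|^2\lesssim n^2\,\Gamma_n(\eta)^2\sum_l\|g_l\|_2^2.\]
\end{thm}

Write $\|g\|^2=\sum_l\|g_l\|_2^2$, $\ell=n+3$ and $b=n+5$. By Fatou's lemma we may assume that $g_l=0$ for $l>K$.

\subsection{Choice of the grid}
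Translate the grid by a uniformly distributed point of $[0,L_{K+2b})^d$. Call $x$ \emph{good} if, for every $l<K+2b$, it is at distance at least $L_l$ from the boundary of its cube in $\cD_{l+1}$. Each point is good with probability at least $\frac12$.

Fix a nonnegative Schwartz function of integral $1$ with spectrum in the unit ball. Let $\vartheta_l$ be its $L_1$-normalized dilate by $L_{l+2}$. Let $\varepsilon_l(x)$ be the integral of $\vartheta_l(x-\cdot)$ outside the cube of $\cD_{l+3}$ containing $x$. For $l\leq K$, the expectation of $\varepsilon_l(x)^2$ is $O(L_{l+2}/L_{l+3})$. So
\[\Xi=\sum_l\big(\|\varepsilon_lg_l\|_2+\|\varepsilon_l\nabla g_l\|_2\big)\]
has second moment $O(\|g\|^2)$.

We now fix the grid and remove the points that are not good from each $E_k$. By averaging, it suffices to prove the theorem for these smaller sets, with $(\|g\|+\Xi)^2$ in place of $\|g\|^2$.

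Let $\pi_{J,l}$ be $\cD_{l+3}$-measurable indicator functions with $\sum_J\pi_{J,l}\leq1$. Then
\begin{equation}\label{eq:orth}
\sum_J\Big\|\sum_l\pi_{J,l}g_l\Big\|_2^2+\sum_J\Big\|\sum_l\pi_{J,l}\nabla g_l\Big\|_2^2\lesssim(\|g\|+\Xi)^2.
\end{equation}
Indeed, the function $(\pi_{J,l}*\vartheta_l)g_l$ has spectrum in $\{\frac12L_{l+1}^{-2}\leq|h|\leq2L_l^{-1}\}$. These sets have bounded overlap, so Plancherel's theorem handles the smoothed sums. The error is controlled by $\sum_J|\pi_{J,l}-\pi_{J,l}*\vartheta_l|\leq2\varepsilon_l$. The same argument applies to the gradients.

\subsection{Making the densities predictable}
We move each part of $E_k$ to coarser scales until its density stops decreasing. Let $E_k^0=E_k$. Suppose that $E_k^i$ has density at most $2^{-i}\eta$ in the cubes of $\cD_{k+ib}$. Let $U_k^i$ be the union of the cubes of $\cD_{k+(i+1)b}$ in which its density exceeds $2^{-i-1}\eta$. Set
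\[F_k^i=E_k^i\cap U_k^i,\qquad E_k^{i+1}=E_k^i\setminus U_k^i.\]
For $0\leq r\leq K$, define
\[F_r=\bigcup_{k+ib=r}F_k^i,\qquad\beta_r=\sum_{k+ib=r}2^{-i}\eta\,1_{U_k^i},\]
and let $F_r=\emptyset$, $\beta_r=0$ for all other $r$. The sets $F_r$ are disjoint, and
\begin{equation}\label{eq:split}
\sum_k1_{E_k}\sum_{l\geq k+\ell}g_l=\sum_{i\geq0}\sum_k1_{E_k^{i+1}}\sum_{0\leq l-(k+ib+\ell)<b}g_l+\sum_r1_{F_r}\sum_{l\geq r+\ell}g_l.
\end{equation}
By \eqref{eq:sparse}, the term of index $i$ has norm $O(\sqrt b\,\Gamma_n(2^{-i}\eta)\|g\|)$. These bounds are summable in $i$, so it remains to estimate the last sum.

By construction $\beta_r$ is $\cD_{r+b}$-measurable, and
\begin{equation}\label{eq:budget}
\E_r1_{F_r}\leq\beta_r\leq2\,\E_{r+b}1_{F_r},\qquad\beta_r\leq2\eta.
\end{equation}
As $F_r\subset\bigcup_{k\leq r}E_k$, it follows that $\E_l\sum_{r\leq l}\beta_r\leq4b\eta$. Expanding the power and conditioning successively, starting with the smallest index, we get
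\begin{equation}\label{eq:moments}
\E_l\Big(\sum_{r\leq l}\beta_r\Big)^q\leq q!\,(4b\eta)^q\qquad(q=1,2,\dots).
\end{equation}

\subsection{Chaining}
Let $\Lambda_l=\eta^{-1}\sum_{r>l-\ell}\beta_r$. This function is $\cD_{l+3}$-measurable and is nonincreasing in $l$. The intervals
\[I_r=(\Lambda_{r+\ell},\Lambda_{r+\ell-1}]\]
are disjoint and have lengths $\beta_r/\eta\leq2$.

Where $\beta_r>0$, let $j\geq0$ be minimal such that $I_r$ meets $2^{-j}\Z$, and let $\theta_r$ be the largest point of this intersection. Then $\theta_r$ is $\cD_{r+b}$-measurable. Moreover $l\geq r+\ell$ if and only if $\Lambda_l<\theta_r$.

The binary expansion of $\theta_r$ partitions $[0,\theta_r)$ into unit intervals and at most one dyadic interval of each length $2^{-j}$, $j\geq1$. We give each interval $J$ of this partition a type:
\begin{itemize}
\item type $j\geq1$ if $|J|=2^{-j}$;
\item type $-j\leq0$ if $|J|=1$ and $j\leq\theta_r-\sup J<j+1$.
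\end{itemize}
Each type occurs at most once. For a dyadic interval $J$, put
\[\pi_{J,l}=1_{\{\Lambda_l\in J\}},\qquad g_J=\sum_l\pi_{J,l}g_l.\]
Let $F_{J,\sigma}$ be the set of points $x$ that belong to some $F_r$ and for which $J$ occurs with type $\sigma$ in $[0,\theta_r(x))$. The last sum in \eqref{eq:split} equals $\sum_\sigma\sum_J1_{F_{J,\sigma}}g_J$. For fixed $\sigma$, the relevant intervals $J$ are disjoint, and so are the sets $F_{J,\sigma}$.

Set $\delta_j=2^{-j}$ for $j\geq0$, and $\delta_{-j}=\min(1,(b/j)^{8d})$ for $j\geq1$. We shall prove that
\begin{equation}\label{eq:type}
\sum_J\|1_{F_{J,\sigma}}g_J\|_2^2\lesssim\Gamma_n(\delta_\sigma\eta)^2(\|g\|+\Xi)^2.
\end{equation}
Since $\sum_\sigma\delta_\sigma^{1/(4d)}\lesssim b$, the theorem then follows from the triangle inequality.

Fix $J$ and $\sigma$. For $l_0\geq\ell$, the set $\{\Lambda_{l_0}<\sup J\leq\Lambda_{l_0-1}\}$ is a union of cubes of $\cD_{l_0+2}$. As $l_0$ varies, these cubes are disjoint and cover $F_{J,\sigma}$. Let $Q$ be one of them. On $Q$, the function $g_J$ coincides with a fixed sum $u_Q$ of functions $g_l$ with $l\geq l_0$. Also, only indices $r\leq l_0-\ell$ contribute to $F_{J,\sigma}\cap Q$.

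We claim that $F_{J,\sigma}\cap Q$ has density $O(\delta_\sigma\eta)$ in the cubes of $\cD_{l_0-\ell}$. By \eqref{eq:budget} and the measurability of $\theta_r$, this density is at most $\eta\,\E_{l_0-\ell}\sum'|I_r|$. Here $\sum'$ runs over the indices $r$ for which $J$ occurs with type $\sigma$.

Suppose that $\sigma=j\geq1$. For these indices, $\theta_r\in[\sup J,\sup J+2^{-j})$. Also $I_r$ does not meet $2^{1-j}\Z$, by minimality, so $|I_r|<2^{1-j}$. Hence $\sum'|I_r|\leq5\cdot2^{-j}$.

Suppose that $\sigma=-j\leq0$. In the same way $\sum'|I_r|\leq5$. Moreover this sum is empty unless $\sum_{r\leq l_0-\ell}\beta_r\geq j\eta$. The claim follows from \eqref{eq:moments} with $q=8d$.

Let $\chi_Q\in C_c^\infty(Q)$ be equal to $1$ at distance at least $L_{l_0+1}$ from the boundary of $Q$, with first and second derivatives $O(L_{l_0+1}^{-1})$. It equals $1$ on $F_{J,\sigma}\cap Q$, because these points are good. Apply \eqref{eq:sparse2} to $\chi_Qu_Q$, with $k=l_0-\ell$. Since $k+n+1=l_0-2$, we obtain
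\[\|1_{F_{J,\sigma}}g_J\|_{L_2(Q)}\lesssim\Gamma_n(\delta_\sigma\eta)\big\||u_Q|+|\nabla u_Q|+L_{l_0-2}|Hu_Q|\big\|_{L_2(Q)}.\]
Square this inequality and sum over $Q$ and $J$. The first two terms are bounded by \eqref{eq:orth}. For the third one, $L_{l_0-2}|Hu_Q|\leq\sum_{l\geq\ell}\pi_{J,l}L_{l-2}|Hg_l|$ on $Q$, and
\[\sum_{l\geq\ell}L_{l-2}\|Hg_l\|_2\leq\sum_{l\geq\ell}L_{l-2}L_l^{-1}\|g_l\|_2\lesssim\|g\|.\]
This proves \eqref{eq:type} and Theorem~\ref{thm:carleson}.\qed

\subsection{Overlapping sets}
We shall also need a version in which the sets are not disjoint.

\begin{cor}\label{cor:overlap}
Let $n\geq2$ and $\eta\leq\frac12$. For $j\geq2$, let $G_j$ be a union of cubes of $\cD_{j-1}$. Assume that $\sum_{j\leq l-2}|G_j\cap Q|\leq\eta|Q|$ for all $l$ and all $Q\in\cD_l$. Then
\[\sum_j\int_{G_j}|P_{j+n+5}f|^2\lesssim n^2\,\Gamma_n(\eta)^2\|f\|_2^2.\]
\end{cor}
\begin{proof}
We may restrict $j$ to one class modulo $3$. Let $G_j^i$ be the set of points of $G_j$ that belong to exactly $i-1$ sets $G_{j'}$ with $j'<j$. For each $i$, these sets are disjoint.

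We show by induction that $(G_j^i)_j$ satisfies the hypothesis with $\eta^i$ in place of $\eta$. We have $G_j^{i+1}\subset G_j\cap\bigcup_{j'\leq j-3}G_{j'}^i$. So $G_j^{i+1}$ has density at most $\eta^i$ in each cube of $\cD_{j-1}$ contained in $G_j$. Summing over $j$ gives the induction step.

Any cube of side $L_l$ is covered by $2^d$ cubes of $\cD_l$. So Theorem~\ref{thm:carleson} applies to $E_{j+2}=G_j^i$ and $g_l=(P_l-P_{l+1})f$, with density $2^d\eta^i$. It remains to sum over $i$.
\end{proof}

\section{Boundedness of the multiplier}\label{sec:final}

Let $T=\sum_{j\geq2}T_j$, and let $M$ be the uncentered maximal operator over cubes. Theorem~\ref{thm:main} is a consequence of the next lemma.

\begin{lem}\label{lem:CZ}
Let $E$ have finite measure, and let $0<\eta\leq\frac12$. Assume that $f\in L_2$ satisfies $|f|\leq1$ and vanishes on $\{M1_E>\eta\}$. Then
\[\int_E|Tf|^2\lesssim|\log\eta|^5\,\eta^{1/d}\big(\|f\|_2^2+|E|/\eta\big).\]
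\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Lemma~\ref{lem:CZ}]
By interpolation and duality, it is enough to show that $T$ is of restricted weak type $(p,p)$ for $2<p<p_d$. We prove that, for $|f|\leq1_F$,
\begin{equation}\label{eq:rwt}
\int_E|Tf|^2\lesssim_p|E|^{1-2/p}|F|^{2/p}.
\end{equation}
If $|E|\geq|F|$, this follows from the $L_2$ bound. Otherwise choose $I\geq1$ with $2^{I-1}\leq|F|/|E|<2^I$. Let $\Omega_i=\{M1_E>2^{-i}\}$, so that $|\Omega_i|\lesssim2^i|E|$.

Write $f=f_0+\dots+f_I$, where $f_0=f1_{\Omega_1}$, $f_I=f1_{\Omega_I^c}$, and $f_i=f1_{\Omega_{i+1}\setminus\Omega_i}$ for the other indices. Then $\|f_i\|_2^2\lesssim2^i|E|$ for all $i$. Use the $L_2$ bound for $f_0$, and the lemma with $\eta=2^{-i}$ for $f_i$. We get
\[\|Tf\|_{L_2(E)}\lesssim\sum_{i=0}^I(1+i)^{5/2}\big(2^{i(1-1/d)}|E|\big)^{1/2}\lesssim I^{5/2}\big(|E|^{1/d}|F|^{1-1/d}\big)^{1/2}.\]
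Since $1-2/p<1/d$, this implies \eqref{eq:rwt}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:CZ}}
Let $n=2+\lceil\log_2(1/\eta)\rceil$. Then $\Gamma_n(\eta')^2\lesssim\eta'^{1/d}$ whenever $\eta'\geq\eta$.

For $x\in E$, let $k(x)$ be the least $k\geq0$ such that, for all $l\geq k$, the density of $E$ in the cube of center $x$ and side $2L_l$ is at most $\eta$. Let $E_k=\{x\in E:k(x)=k\}$. These sets satisfy the hypothesis of Theorem~\ref{thm:carleson}, with $2^d\eta$ in place of $\eta$. On $E_k$, we split $Tf=\sum_jT_jf$ according to the value of $j-k$.

\emph{The terms $j\leq k-3$.} If $x\in E_k$ with $k\geq1$, then $f$ vanishes within distance $L_{k-1}$ of $x$. By Lemma~\ref{lem:kernel}, $\sum_{j\leq k-3}|T_jf(x)|\lesssim1$. These terms contribute $O(|E|)$.

\emph{The terms $j\geq k+n+3$.} By Theorem~\ref{thm:carleson}, they contribute $O(n^2\eta^{1/d}\|f\|_2^2)$.

\emph{The other terms.} There are $n+5$ remaining values of $i=j-k$, all at least $-2$. It suffices to prove, for each of them, that
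\begin{equation}\label{eq:lag}
\sum_{j\geq2}\int_{E_{j-i}}|T_jf|^2\lesssim n^3\eta^{1/d}\big(\|f\|_2^2+|E|/\eta\big).
\end{equation}
Here $E_k$ is empty for $k<0$.

Fix a grid, and let $\Phi_j$ be the weight of Theorem~\ref{thm:weight} for $T_j$ and $w=1_{E_{j-i}}$. Then
\[\sum_j\int\Phi_j^d\lesssim|E|,\qquad\sum_{j\leq l-2}\int_Q\Phi_j^d\leq C_1\eta|Q|\quad(Q\in\cD_l),\]
for some $C_1\geq1$. The second inequality follows from \eqref{eq:local}, because $j-i\leq l$ when $j\leq l-2$.

Let $v_j=(P_{j-2}-P_{j+n+5})f$, so that $T_jf=T_jv_j$. Apply \eqref{eq:weight} to $v_j1_{\{\Phi_j\leq1\}}$, and the $L_2$ bound to $v_j1_{\{\Phi_j>1\}}$. This gives
\begin{equation}\label{eq:levels}
\int_{E_{j-i}}|T_jf|^2\lesssim\int\min(\Phi_j,1)|v_j|^2\lesssim\lambda\|v_j\|_2^2+\sum_\mu\mu\int_{\{\Phi_j>\mu\}}|v_j|^2.
\end{equation}
Here $\lambda=(2C_1\eta)^{1/d}$, and $\mu$ runs over the $O(n)$ powers of $2$ in $[\lambda,1]$. By Plancherel's theorem $\sum_j\|v_j\|_2^2\lesssim n\|f\|_2^2$, which takes care of the first term. In the sum over $\mu$, we treat the two parts of $v_j$ separately.

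The set $\{\Phi_j>\mu\}$ is a union of cubes of $\cD_{j-1}$. Since $|f|\leq1$, the $L_2$ bound and Lemma~\ref{lem:kernel} give $\E_{j-1}|P_{j-2}f|^2\lesssim1$. Therefore
\[\sum_\mu\mu\sum_j\int_{\{\Phi_j>\mu\}}|P_{j-2}f|^2\lesssim\sum_\mu\mu^{1-d}|E|\lesssim\eta^{1/d}|E|/\eta.\]
For each $\mu$, the sets $\{\Phi_j>\mu\}$ satisfy the hypothesis of Corollary~\ref{cor:overlap}, with constant $C_1\eta\mu^{-d}\in[\eta,\frac12]$. Therefore
\[\sum_\mu\mu\sum_j\int_{\{\Phi_j>\mu\}}|P_{j+n+5}f|^2\lesssim\sum_\mu\mu\,n^2(\eta\mu^{-d})^{1/d}\|f\|_2^2\lesssim n^3\eta^{1/d}\|f\|_2^2.\]
Inserting these bounds in \eqref{eq:levels} proves \eqref{eq:lag}, and the lemma.\qed

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
We may assume that $u$ is not constant. After a dilation, $u$ is a periodic function on $\R^d$ with spectrum in the unit sphere. Normalize it so that the mean of $|u|^2$ is $1$. For $k$ large enough, $\E_{k-1}|u|^2\leq2$ everywhere.

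Fix a nonzero Schwartz function $\varphi$ with compact spectrum, and let $f(x)=u(x)\varphi(x/r)$. For $r$ large we have $P_kf=f$. Apply \eqref{eq:Lp}, divide by $r^{d/p_d}$, and let $r\to\infty$. The left side tends to $\|\varphi\|_{p_d}$ times the normalized $L_{p_d}$ norm of $u$. The upper limit of the right side is $O(\|\varphi\|_{p_d})$. The constant in \eqref{eq:Lp} does not depend on $k$, so the theorem follows.
\end{proof}

We end by returning to \cite{dlS}. Let $f_d(\delta)$ be the function defined there, which measures how much a family of $\delta$-tubes with disjoint translates can be compressed. By \cite[Corollary 1.10]{dlS}, Theorem~\ref{thm:main} implies
\[\int_0^1f_d(\delta)^\alpha\,\frac{d\delta}\delta=\infty\qquad\text{for every }0<\alpha<\frac1{2d}.\]
In particular it contains the form of the Kakeya conjecture stated as Conjecture~1.2 in \cite{dlS}. It also shows that the integrability criterion of \cite{dlS}, for the failure of the operator space approximation property of $L_p(\mathcal L\,\mathrm{SL}_{2d-1}(\Z))$, is never satisfied when $|\frac1p-\frac12|<\frac1{2d}$.

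\end{document}
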